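\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bH}{\mathbb H}
\newcommand{\bI}{\mathbb I}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\WO}{W_c\Omega}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Gr}{\mathbf{Gr}}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{A real B\'ezout theorem and degeneracy loci on real Grassmannians}
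\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a system of continuous equations on a product of $k$ spheres, each odd or even in each variable, has a solution whenever the dimension count allows one with a sublinear margin. This forces degeneracy loci on real Grassmannians to be nonempty far beyond the range of mod $2$ Schubert calculus. It also shows that Ramos's conjecture on hyperplane equipartitions is asymptotically true for every fixed number of hyperplanes. The proof uses Morava $E$-theory and the de Rham--Witt complex.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $a$ be a nonzero vector in $\bF_2^k$. An \emph{equation of type $a$} on $S^{d_1}\times\cdots\times S^{d_k}$ is a continuous real function which is odd in the $i$-th variable when $a_i=1$ and even in it when $a_i=0$. Equivalently, it is a section of a line bundle on a product of real projective spaces. We want to know when \emph{every} system consisting of $n_a$ equations of type $a$, for each $a$, has a common zero.

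There is an obvious necessary condition. For $J\subset\{1,\dotsc,k\}$ put
\[
n(J)=\sum_{\supp a\subset J}n_a,\qquad d(J)=\sum_{i\in J}d_i .
\]
If $n(J)>d(J)$ for some $J$, a generic system has no zero. For multihomogeneous equations on complex projective spaces, B\'ezout's theorem shows that this is the only obstacle. For $k=1$ the same is true over the reals, by the Borsuk--Ulam theorem.

We came to the general case from Schubert calculus. In \cite{Ni}, Nicolaescu computes the intersections of Schubert-like cycles on the Grassmannian of hermitian lagrangians, with the aim of locating the parameters at which a family of selfadjoint operators degenerates. His cycles are real, so intersection points come with signs. Still, the cohomology ring is torsion free and signed counts force the degeneracies. He ends by suggesting that the geometry of the cycles holds homotopy information which the ring does not see.

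For families of real matrices, such finer information is needed even to decide whether a degeneracy occurs. Consider the $k$-planes in $\bR^n$ which are isotropic for $m$ given skew forms. The expected dimension of this locus is positive until $m$ is about $2n/(k-1)$, and over $\mathbb C$ such planes exist in the whole range \cite{BGH}. Over $\bR$, the mod $2$ class of the locus pulls back to $\prod_{i<j}(t_i+t_j)^m$ on the flag manifold. If $m$ is a power of $2$, this class vanishes as soon as $m\ge n/(k-1)$. Nothing in it tells us whether the real locus can be removed in the remaining half of the range.

The standard tool for such questions is the ideal-valued index of Fadell and Husseini \cite{FH}; see \cite{BK,DK,MVZ,Ra} for typical uses. It rests on mod $2$ cohomology and, as in the example, usually misses the dimension count by a constant factor. For $k=2$ one can do better with complex cobordism. This is the method of Astey \cite{As} and Davis \cite{Da} for axial maps, and it is the closest precedent for our work. We do not know of an earlier general result with the correct leading term for $k\ge3$.

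The main result of this paper, Theorem \ref{th: main}, says that the dimension count is asymptotically the only obstacle. Put $d=\sum_i d_i$ and $\gamma=1/(k+2)$. There is a constant $C_k$ such that every system has a zero provided that
\begin{equation*}
n(J)+C_k\,d^{1-\gamma}\le d(J)\qquad\text{for all }J\ne\emptyset .
\tag{$\dag$}\label{tag: dag}
\end{equation*}
As a consequence, let $V$ be a representation of $O(k)$ with no nonzero vector fixed by the diagonal matrices. Then every section of the associated bundle over $\Gr_k(\bR^n)$ has a zero if $\dim V\le\dim\Gr_k(\bR^n)-o(n)$; see Corollary \ref{cor: gr}. In particular, the real isotropic planes above exist in essentially the whole complex range.

A second consequence concerns the Gr\"unbaum--Hadwiger--Ramos problem, surveyed in \cite{BFHZ}. Let $\Delta(j,k)$ be the least dimension in which any $j$ masses can be cut simultaneously into $2^k$ equal parts by $k$ hyperplanes. Ramos \cite{Ra} proved that $\Delta(j,k)\ge\lceil(2^k-1)j/k\rceil$ and conjectured equality. The best general upper bound known to us is that of Mani-Levitska, Vre\'cica and \v Zivaljevi\'c \cite{MVZ},
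\[
\Delta(2^t+s,k)\le2^{t+k-1}+s,\qquad 0\le s<2^t .
\]
For large $j$ it exceeds the conjectured value by a factor of at least $k/4$. In Corollary \ref{cor: ghr} we show that for every fixed $k$
\begin{equation*}
\Delta(j,k)=\frac{2^k-1}{k}\,j+O_k\bigl(j^{1-\gamma}\bigr).
\tag{$\ddag$}\label{tag: ddag}
\end{equation*}
These results are asymptotic. We do not obtain the exact value of $\Delta(j,k)$, and we say nothing about the case where $k$ grows with the dimensions.

Let us indicate how the proof works. We compute the Euler class in a Morava $E$-theory of height $k$ and map it to Drinfeld's ring of level structures \cite{Dr}. The relevance of such rings to finite abelian groups goes back to \cite{HKR}; see also \cite{JW} for related calculations in cobordism. In Drinfeld's ring the number $2$ is not zero, but vanishes to order $2^k-1$. An even intersection number is therefore not lost. Each factor of $2$ merely uses up a bounded amount of expected dimension.

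It remains to show that suitable coefficients of a product of linear forms are not too divisible by $2$. We have no closed formula for these coefficients. Moreover, for $k\ge3$ the arrangement of all linear forms over $\bF_2$ has no lift to characteristic zero. We read the coefficients as residues in the de Rham--Witt complex of a compactification of this arrangement. Two known ideas enter here. One is the representation of twisted cohomology classes by global logarithmic forms, as in \cite{ESV}. The other is the logarithmic bound on the denominators that arise when the order of a form along a divisor is changed, as in \cite{AKR}. The resulting statement is similar in spirit to the theorem of Duistermaat and van der Kallen on constant terms \cite{DvK}.

Section \ref{s: 1} derives the algebraic obstruction, and Section \ref{s: 2} reduces it to a question about integer polynomials. Section \ref{s: 3} answers that question. We prove the main theorem in Section \ref{s: 4} and its consequences in Section \ref{s: 5}. The appendix states the facts about the de Rham--Witt complex that we use.

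\section*{Notations and conventions}

\begin{itemize}
\item We fix $k\ge2$ and set $q=2^k$, $\nu=k-1$, $\gamma=1/(k+2)$, $\bI_k=\{1,\dotsc,k\}$.
\item $A=\bF_2^k$ has the basis $e_1,\dotsc,e_k$, and $A^\times=A\setminus\{0\}$. We write $\supp a=\{i;\ a_i=1\}$.
\item $G=\{\pm1\}^k$ acts on a product of $k$ spheres by the antipodal maps. We denote by $\bR_a$ the real line on which $\epsilon\in G$ acts by $\prod_{i\in\supp a}\epsilon_i$.
\item For families $(m_a)_{a\in A^\times}$ and $(N_i)_{i\in\bI_k}$ and for $J\subset\bI_k$ we set $m(J)=\sum_{\supp a\subset J}m_a$ and $N(J)=\sum_{i\in J}N_i$.
\item $\ell_a=\sum_{i\in\supp a}u_i\in\bZ[u_1,\dotsc,u_k]$. We use the same symbol for its reduction mod $2$.
\item $v$ is the $2$-adic valuation.
\end{itemize}

\section{Euler classes and level structures}\label{s: 1}

Let $\mathbf E$ be the Morava $E$-theory of a formal group of height $k$ over $\bF=\overline{\bF}_2$. It is an even periodic commutative $S$-algebra \cite{GH}, and $\pi_0\mathbf E=W(\bF)[[v_1,\dotsc,v_{k-1}]]$. We use the periodicity to place all Euler classes in degree $0$, and we write $[2](T)$ for the $2$-series of the formal group law.

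Let $\mathbb T=(S^1)^k$, with basic line bundles $L_1,\dotsc,L_k$ over $B\mathbb T$. The function spectrum $R=F(B\mathbb T_+,\mathbf E)$ is an even periodic commutative $S$-algebra, and
\[
\pi_0R=\pi_0\mathbf E[[u_1,\dotsc,u_k]],\qquad u_i=e(L_i),
\]
is a regular local ring of dimension $2k$. Let $x_a\in\pi_0R$ be the Euler class of $\bigotimes_{i\in\supp a}L_i$, that is, the formal sum of the $u_i$ with $i\in\supp a$. We put $x_0=0$.

We need the following theorem of Drinfeld \cite[Prop.~4.3]{Dr}. The ring $D$ classifying full level $2$ structures on the formal group of $\mathbf E$ is a quotient of $\pi_0R$. It is a regular local ring of dimension $k$, with maximal ideal $\fm=(u_1,\dotsc,u_k)$. In $D$ we have $[2](u_i)=0$, and
\[
[2](T)=(\text{unit})\cdot\prod_{a\in A}(T-x_a)\quad\text{in }D[[T]].
\]
Thus $\operatorname{gr}_\fm D=\bF[u_1,\dotsc,u_k]$ and $x_a\equiv\ell_a(u)\bmod\fm^2$. Comparing the coefficients of $T$ in the last identity, we see that the initial form of $2\in D$ is a nonzero constant multiple of
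\begin{equation}\label{eq: delta}
\delta=\prod_{a\in A^\times}\ell_a,\qquad\deg\delta=q-1 .
\end{equation}

\begin{proposition}\label{prop: obstr}
Let $\Lambda_i\ge1$ and $M_a\ge0$ be integers. Suppose that there is a $G$-map
\[
S^{2\Lambda_1-1}\times\cdots\times S^{2\Lambda_k-1}\longrightarrow\bigoplus_{a\in A^\times}\bR_a^{2M_a}
\]
without zeros. Then $\prod_ax_a^{M_a}\in(u_1^{\Lambda_1},\dotsc,u_k^{\Lambda_k})$ in $D$.
\end{proposition}

\begin{proof}
Let $Y=\prod_i\bR\bP^{2\Lambda_i-1}$. We map $Y$ to $B\mathbb T$ by the complexified tautological bundles. The given map is a nowhere zero section of a complex vector bundle on $Y$ whose Euler class is the image of $\prod_ax_a^{M_a}$. So it suffices to prove that
\[
\ker\bigl(\pi_0R\to\mathbf E^0(Y)\bigr)\subset I:=\ker\bigl(\pi_0R\to D/(u_1^{\Lambda_1},\dotsc,u_k^{\Lambda_k})\bigr).
\]
We will construct an $R$-module $K$ with $\pi_0K=\pi_0R/I$ and show that $R\to K$ factors through $F(Y_+,\mathbf E)$. We work in the homotopy category of $R$-modules \cite{EKMM}.

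The kernel of $\pi_0R\to D$ is generated by $k$ elements of a regular system of parameters, since both rings are regular. The $u_i^{\Lambda_i}$ form a regular sequence in $D$. Hence $I$ is generated by a regular sequence $z_1,\dotsc,z_{2k}$. Set
\[
K=R/z_1\wedge_R\cdots\wedge_RR/z_{2k}.
\]
Then $\pi_0K=\pi_0R/I$. In the exact sequence
\[
\pi_1(R/z_i)\to[R/z_i,R/z_i]_R\to\pi_0(R/z_i)
\]
the first group vanishes. Multiplication by $z_i$ has image zero in the third group, so it is null on $R/z_i$. It is then null on $K$. Thus every element of $I$ acts on $K$ by the null map.

Up to homotopy, $Y$ is obtained from $B\mathbb T$ by passing successively to the sphere bundles of
\[
L_1^{\otimes2},\dotsc,L_k^{\otimes2},\qquad L_1^{\oplus\Lambda_1},\dotsc,L_k^{\oplus\Lambda_k}.
\]
Their Euler classes $[2](u_i)$ and $u_i^{\Lambda_i}$ all lie in $I$. If $Y''\to Y'$ is one of these sphere bundles and $z$ is its Euler class, the Thom isomorphism gives a cofibre sequence of $R$-modules
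\[
F(Y'_+,\mathbf E)\xrightarrow{\ z\ }F(Y'_+,\mathbf E)\longrightarrow F(Y''_+,\mathbf E).
\]
Any $R$-module map $\phi:F(Y'_+,\mathbf E)\to K$ satisfies $\phi\circ z=z\circ\phi=0$, so it extends to $F(Y''_+,\mathbf E)$. Starting with $R\to K$, we obtain the factorization after $2k$ steps.
\end{proof}

\section{Reduction to integer polynomials}\label{s: 2}

The classes $x_a$ are power series which we know only to first order. After raising them to a large power of $2$, that is all we need to know.

\begin{proposition}\label{prop: transfer}
Let $g=\prod_a\ell_a^{m_a}\in\bZ[u]$ and $y=\prod_ax_a^{m_a}\in D$. Let $N_i,c,r$ be positive integers with $2^{r-c}\ge qc$. If
\[
g^{2^r}\notin\bigl(2^c,u_1^{2^rN_1},\dotsc,u_k^{2^rN_k}\bigr)\quad\text{in }\bZ[u],
\]
then $y^{2^r}\notin\bigl(u_1^{2^rN_1},\dotsc,u_k^{2^rN_k}\bigr)$ in $D$.
\end{proposition}

\begin{proof}
Let $e=\deg g$ and write $g^{2^r}=\sum_\alpha g_\alpha u^\alpha$. Call $\alpha$ \emph{small} if $\alpha_i<2^rN_i$ for all $i$. Let $\kappa$ be the least value of $v(g_\alpha)$ for small $\alpha$. By hypothesis $\kappa<c$, so
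\begin{equation}\label{eq: room}
2^{r-\kappa}>(q-1)\kappa .
\end{equation}
Let $P\in\bF_2[u]$ be the sum of the small monomials $u^\alpha$ with $v(g_\alpha)=\kappa$.

The polynomial $u_i\partial_{u_i}(g^{2^r})$ is divisible by $2^r$, so $2^r$ divides $\alpha_ig_\alpha$. For a monomial of $P$ we deduce that $2^{r-\kappa}$ divides $\alpha_i$, and hence $\alpha_i\le2^rN_i-2^{r-\kappa}$. By \eqref{eq: delta} and \eqref{eq: room}, every monomial of the nonzero polynomial $\delta^\kappa P$ is small. Its degree is $\sigma=2^re+(q-1)\kappa$.

Denote by $I$ the ideal $(u_i^{2^rN_i})_i$ of $D$. Modulo $I$, the element $g(u)^{2^r}\in D$ equals the sum of its small terms. This sum has order $\sigma$, and its initial form is a nonzero multiple of $\delta^\kappa P$.

Next, write $y=g(u)+z$ with $z\in\fm^{e+1}$. For $1\le j\le2^r$ we have
\[
\binom{2^r}{j}g(u)^{2^r-j}z^j\in\fm^{\,2^re+j+(q-1)(r-v(j))}.
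\]
The exponent on the right exceeds $\sigma$. This is clear if $r-v(j)>\kappa$. Otherwise $j\ge2^{r-\kappa}$ and we use \eqref{eq: room}.

Thus $y^{2^r}$ is congruent modulo $I$ to an element whose initial form is a nonzero multiple of $\delta^\kappa P$. The initial ideal of $I$ is generated by the $u_i^{2^rN_i}$, because these form a regular sequence in $\operatorname{gr}_\fm D$. It contains no nonzero sum of small monomials, so $y^{2^r}\notin I$.
\end{proof}

\section{Products of linear forms}\label{s: 3}

We begin with the geometry. In $\bP^\nu$ over $\bF_2$, with homogeneous coordinates $u_1,\dotsc,u_k$, let $U$ be the complement of the hyperplanes $\ell_a=0$, $a\in A^\times$. A proper nonzero subspace $F\subset A$ determines the flat
\[
Z_F=\{\ell_a=0;\ a\in F\},\qquad\dim Z_F=\nu-\dim F .
\]
We call $F$ a \emph{coordinate} subspace if it is spanned by some of the $e_i$.

Let $X\to\bP^\nu$ be the wonderful model of De Concini and Procesi \cite{DP}, obtained by blowing up all the flats in order of increasing dimension. It has the following standard properties.
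\begin{itemize}
\item $X$ is smooth and projective, and $X\to\bP^\nu$ is an isomorphism away from the flats of codimension at least $2$.
\item $E=X\setminus U$ is a simple normal crossing divisor. It has one component $E_F$ for each $F$, lying over $Z_F$.
\item The order of $\ell_a/\ell_b$ along $E_F$ is $\mathbf 1_F(a)-\mathbf 1_F(b)$.
\item For each ordered basis $b_1,\dotsc,b_k$ of $A$, the functions $t_j=\ell_{b_j}/\ell_{b_{j+1}}$, $1\le j\le\nu$, identify an open subset of $X$ with an open neighborhood of $0$ in $\bA^\nu$. On it $E=\{t_1\cdots t_\nu=0\}$, and $t_j=0$ is the component indexed by the span of $b_1,\dotsc,b_j$. These charts cover $X$.
\end{itemize}
We denote by $y_0$ the origin of the chart $t_j=u_j/u_{j+1}$, and by $T\subset\bP^\nu$ the torus $u_1\cdots u_k\neq0$. Near $y_0$ the open sets $U$ and $T$ agree.

For a divisor $\Gamma$ supported on $E$ we abbreviate
\[
\Omega^\bullet_c(\Gamma)=\WO^\bullet_X(\log E)(\Gamma)\subset j_*\WO_U^\bullet,
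\]
where $j:U\to X$ is the inclusion. This is the twisted logarithmic de Rham--Witt complex of level $c$, recalled in Appendix \ref{s: a}.

Since $U$ is open in an affine space, every divisor on $X$ is linearly equivalent to one supported on $E$. By fact (W3) of the appendix, we can therefore fix an ample divisor $H=\sum_Fh_FE_F$ such that
\begin{equation}\label{eq: serre}
H^i\bigl(X,\Omega_c^l(H)\bigr)=0\qquad\text{for all }i>0,\ l\ge0,\ c\ge1 .
\end{equation}
Set $h=\max_F|h_F|$ and $B_k=(q+k+1)(h+1)$. These numbers depend only on $k$.

\begin{theorem}\label{th: witt}
Let $m_a\ge0$ and $N_i$ be integers such that
\[
m(J)+B_k\le N(J)\qquad\text{for all nonempty }J\subset\bI_k .
\]
Put $\lambda=\lfloor\log_2N(\bI_k)\rfloor$, $c=k\lambda+1$ and $g=\prod_a\ell_a^{m_a}$. Then for all $r\ge c$
\[
g^{2^r}\notin\bigl(2^c,u_1^{2^rN_1},\dotsc,u_k^{2^rN_k}\bigr)\subset\bZ[u].
\]
\end{theorem}

\begin{proof}
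We first normalize the data. Replacing $N_i$ by $N_i-m_{e_i}$, we may assume that $m_{e_i}=0$ for all $i$. This can only decrease $c$, which strengthens the conclusion. Let $A'=A^\times\setminus\{e_1,\dotsc,e_k\}$, and put
\[
\mu_a=m_a+h+1\quad(a\in A'),\qquad \tau_i=N_i-h-1 .
\]
The hypothesis for $J=\bI_k$ gives $\sum\mu_a\le\sum \tau_i$. We increase the exponent $m_{(1,\dotsc,1)}$ until equality holds. This multiplies $g$ by a polynomial, which again strengthens the conclusion. It does not affect the hypothesis for the proper subsets $J$, and that is all we use from now on.

Consider the rational function
\[
f=\prod_{a\in A'}\ell_a^{\mu_a}\Big/\prod_iu_i^{\tau_i}
\]
on $X$, and let $w_F$ be its order along $E_F$. If $F$ is spanned by the $e_i$ with $i\in J$, then
\begin{equation}\label{eq: coord}
w_F-h_F\le m(J)-N(J)+(q+k)(h+1)+h\le0 .
\end{equation}
For every $F$ we have
\begin{equation}\label{eq: size}
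w_F-h_F\le\sum_i\tau_i+h\le N(\bI_k).
\end{equation}
We will work with the complex
\[
\cK^\bullet=[f]\cdot\Omega_c^\bullet(H)=\Omega^\bullet_c(H-\operatorname{div}f)
\]
and the global logarithmic form
\[
\omega_0=\dlog(u_1/u_2)\wedge\cdots\wedge\dlog(u_{k-1}/u_k).
\]
By (W1), a top degree form on $T$ is a finite sum $\sum_\alpha c_\alpha u^\alpha\omega_0$, with $\alpha\in\bZ[1/2]^k$ and $\sum\alpha_i=0$. We call $c_0\in\bZ/2^c$ its \emph{constant term}. The theorem will follow from three facts.

\begin{enumerate}
\item[{\bf A.}] There is a homomorphism $\rho:\bH^\nu(X,j_*\WO_U^\bullet)\to\bZ/2^c$ which takes the class of a form regular on $T$ to its constant term.
\item[{\bf B.}] The class of $2^{k\lambda}\omega_0$ lies in the image of $\bH^\nu(X,\cK^\bullet)$.
\item[{\bf C.}] Every $\theta\in H^0(X,\cK^\nu)$ is regular on $T$. If its constant term is nonzero, then the conclusion of the theorem holds.
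\end{enumerate}

Indeed, $\cK^l\cong\Omega_c^l(H)$ as sheaves of groups. So by \eqref{eq: serre} every class in $\bH^\nu(X,\cK^\bullet)$ is represented by a global section of $\cK^\nu$. By {\bf B} there is such a section $\theta$ with
\[
\rho(\theta)=\rho(2^{k\lambda}\omega_0)=2^{k\lambda}\neq0\quad\text{in }\bZ/2^c .
\]
We conclude by {\bf A} and {\bf C}.

\medskip\noindent{\bf Proof of A.} We use the coordinates $t_j=u_j/u_{j+1}$ centered at $y_0$. Let $M=\WO^\bullet(T)$. Let $M_+\subset M$ be the sum of the components $t^\alpha$ in which some $\alpha_j$ is positive. It is a subcomplex and a module over $W_c(\bF_2[t])$.

Every element of $M/M_+$ is killed by a power of each $[t_j]$. Hence $[s]$ acts invertibly on $M/M_+$ whenever $s\in\bF_2[t]$ and $s(0)\ne0$. The stalk of $j_*\WO_U^\bullet$ at $y_0$ is the localization of $M$ at these elements $[s]$. So the projection $M\to M/M_+$ extends to a map of complexes on the stalk.

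The constant term is defined on $M/M_+$. It kills exact forms, because the differential preserves exponents and vanishes on the component $\alpha=0$. We define $\rho$ by restricting a class to the cohomology of the stalk at $y_0$ and taking the constant term.

\medskip\noindent{\bf Proof of B.} Let $\cJ_F\subset\Omega_c^\bullet(0)$ be the differential ideal generated by the Witt vectors of the ideal of $E_F$. In the following, $F$ runs over the \emph{non-coordinate} subspaces. Set
\[
\cK_+=\bigcap_F\cJ_F,\qquad\cK_-=\Omega_c^\bullet\Bigl(-\sum_Fp_FE_F\Bigr),\qquad p_F=\max(1,w_F-h_F).
\]
We have $\cK_-\subset\cK_+$ because $p_F\ge1$. We have $\cK_-\subset\cK$ by \eqref{eq: coord} and the choice of $p_F$.

\begin{lemma}\label{lemma: omega}
The form $\omega_0$ is a section of $\cK_+$.
\end{lemma}

\begin{proof}
Let $F$ be a non-coordinate subspace and let $J=\{i;\ e_i\in F\}$, so that $|J|<\dim F$. Choose $j_0\notin J$ and consider
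\[
\omega'=\bigwedge_{j\notin J,\ j\ne j_0}\dlog(u_j/u_{j_0}).
\]
Its degree $\nu-|J|$ exceeds $\dim Z_F$. The functions $u_j/u_{j_0}$ are units at the generic point of $E_F$, and their restrictions to $E_F$ are pulled back from $Z_F$. So $\omega'$ restricts to zero on $E_F$. By (W2), it lies in $\cJ_F$ at the generic point of $E_F$.

The functions $u_j/u_{j_0}$ are part of a basis of the character group of $T$. Hence $\omega_0$ is the product of $\omega'$ and a logarithmic form, and it too lies in $\cJ_F$ at that point. By (W2), the quotient $\Omega_c^\bullet(0)/\cJ_F$ has no nonzero sections supported on a proper closed subset of $E_F$. Therefore $\omega_0\in\cJ_F$ everywhere.
\end{proof}

\begin{lemma}\label{lemma: kill}
The cohomology sheaves of $\cK_+/\cK_-$ are killed by $2^\lambda$.
\end{lemma}

\begin{proof}
Work in a chart, and let $F_1,\dotsc,F_\nu$ be the subspaces indexing its coordinate hyperplanes. By (W2), the complex $\cK_+/\cK_-$ is the restriction of a complex of quasi-coherent modules on $\bA^\nu$. The global sections of the latter are the sum of the components $\Omega_\alpha$, $\alpha\ge0$, such that
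\begin{itemize}
\item $\alpha_j>0$ whenever $F_j$ is non-coordinate, and
\item $\alpha_j<p_{F_j}$ for at least one such $j$.
\end{itemize}
If $\alpha$ is not integral, then $\Omega_\alpha$ is acyclic by (W1). If $\alpha$ is integral, then $\Omega_\alpha$ is the Koszul complex of $\alpha$ over $\bZ/2^c$, and its cohomology is killed by each $\alpha_j$. By \eqref{eq: size}, one of these integers satisfies $1\le\alpha_j\le N(\bI_k)$, so that $v(\alpha_j)\le\lambda$.

Thus $2^\lambda$ kills the cohomology of the complex of global sections. The sections over a principal open set $\{s\ne0\}$ are obtained by inverting $[s]^{2^c}$, over which the differential is linear. So the same holds on these open sets.
\end{proof}

The group $\bH^\nu(X,\cK_+/\cK_-)$ has a filtration with $\nu+1=k$ quotients, each killed by $2^\lambda$ according to Lemma \ref{lemma: kill}. By Lemma \ref{lemma: omega} and the long exact sequence, the class of $2^{k\lambda}\omega_0$ lifts from $\bH^\nu(X,\cK_+)$ to $\bH^\nu(X,\cK_-)$. Since $\cK_-\subset\cK$, this proves {\bf B}.

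\medskip\noindent{\bf Proof of C.} Let $e=\deg g$ and $\varphi=g/u_1^e$. Consider the form $\eta=[\varphi]^{-1}\theta$ on $U$. We examine it at the generic point of each hyperplane $\ell_a=0$, where $X$ and $\bP^\nu$ agree.

If $a\in A'$, then $\eta$ is a logarithmic form multiplied by the Teichm\"uller representative of a local equation, raised to a power at least $\mu_a-h-m_a=1$. It is therefore regular there, since $[t]\dlog t=d[t]$.

Along $u_i=0$, the form $\theta$ is a logarithmic form multiplied by such a power with exponent at least $-\tau_i-h=1-N_i$. So $\eta$ has order at least
\[
\beta_i:=1-N_i+e\,\delta_{i1}.
\]

Thus, outside a set of codimension $2$, the form $\eta$ is a section of
\[
\WO^\nu_{\bP^\nu}\bigl(\log(\bP^\nu\setminus T)\bigr)\Bigl(-\sum_i\beta_i\{u_i=0\}\Bigr).
\]
By (W3) it extends to all of $\bP^\nu$. In particular $\eta$ and $\theta=[\varphi]\eta$ are regular on $T$. Applying (W2) in the standard affine charts, we get
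\[
\eta=\sum_\alpha c_\alpha u^\alpha\omega_0,\qquad\text{with }\alpha_i\ge\beta_i\text{ for all }i .
\]

Write $[\varphi]=\sum_\alpha b_\alpha u^\alpha$. The constant term of $\theta$ is $\sum_\alpha b_{-\alpha}c_\alpha$. If it is nonzero, then $b_{-\alpha}\ne0$ in $\bZ/2^c$ for some $\alpha\ge\beta$. By the formula for Teichm\"uller representatives in (W1), for $r\ge c$ the number $b_{-\alpha}$ is the reduction of the coefficient in $g^{2^r}$ of the monomial with exponents
\[
2^r(e\,\delta_{i1}-\alpha_i)\le2^r(N_i-1).
\]
This proves {\bf C} and the theorem.
\end{proof}

\section{The real B\'ezout theorem}\label{s: 4}

\begin{theorem}[Real B\'ezout theorem]\label{th: main}
For every $k\ge2$ there is a constant $C_k$ with the following property. Let $d_1,\dotsc,d_k\ge1$ and $n_a\ge0$, $a\in A^\times$, be integers, and set $d=\sum_id_i$.
\begin{enumerate}
\item[(a)] If $n(J)+C_kd^{1-\gamma}\le d(J)$ for every nonempty $J\subset\bI_k$, then every continuous $G$-map
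\[
S^{d_1}\times\cdots\times S^{d_k}\longrightarrow\bigoplus_{a\in A^\times}\bR_a^{n_a}
\]
has a zero.
\item[(b)] If $n(J)>d(J)$ for some $J$, then there is such a map without zeros.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) We round the dimensions to multiples of a power of $2$, and then apply the results of the previous sections.

Take $C_k\ge4(B_k+q+k)$. The hypothesis for $J=\bI_k$ implies that $d^\gamma\ge C_k$. So by enlarging $C_k$ we may assume that $d$ exceeds any given function of $k$. Choose $r$ with
\[
d^{1-\gamma}\le2^r<2d^{1-\gamma},
\]
and set
\[
m_a=\Bigl\lceil\frac{n_a}{2^{r+1}}\Bigr\rceil,\qquad N_i=\Bigl\lfloor\frac{d_i+1}{2^{r+1}}\Bigr\rfloor .
\]
For every nonempty $J$ we have
\[
N(J)-m(J)\ge\frac{d(J)-n(J)}{2^{r+1}}-k-q\ge B_k .
\]
Thus Theorem \ref{th: witt} applies to $(m_a)$ and $(N_i)$. Moreover $N(\bI_k)\le d^\gamma$. The integer $c$ in that theorem therefore satisfies $2^c\le2d^{k\gamma}$, and
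\[
2^{r-c}\ge\tfrac12d^{1-(k+1)\gamma}=\tfrac12d^{\gamma}\ge qc
\]
for large $d$. In particular $r\ge c$. Theorem \ref{th: witt} and Proposition \ref{prop: transfer} now give
\begin{equation}\label{eq: nonzero}
\prod_ax_a^{2^rm_a}\notin\bigl(u_1^{2^rN_1},\dotsc,u_k^{2^rN_k}\bigr)\subset D .
\end{equation}

Suppose that there is a $G$-map without zeros. Restrict it to the subspheres $S^{2^{r+1}N_i-1}\subset S^{d_i}$, and include $\bR_a^{n_a}$ in $\bR_a^{2^{r+1}m_a}$. Proposition \ref{prop: obstr}, with $\Lambda_i=2^rN_i$ and $M_a=2^rm_a$, contradicts \eqref{eq: nonzero}.

(b) The equations whose types are supported in $J$ form a section of a bundle of rank $n(J)$ over $\prod_{i\in J}\bR\bP^{d_i}$. This manifold has dimension $d(J)<n(J)$, so a section transverse to the zero section has no zeros. Take the other equations to be arbitrary.
\end{proof}

\begin{remark}
The margin in \eqref{tag: dag} cannot be bounded, even for $k=2$. Milgram's nonsingular bilinear maps \cite{Mi} show that it must grow at least like $\log d$ along a sequence of dimensions. We have made no attempt to optimize the exponent $1-\gamma$. Is a margin of $C_k\log d$ always enough?
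\end{remark}

\section{Degeneracy loci and equipartitions}\label{s: 5}

Let $V_k(\bR^n)$ be the manifold of orthonormal $k$-frames in $\bR^n$. Let $\widehat G\subset O(k)$ be the group of signed permutation matrices. It contains $G$ as the diagonal subgroup.

\begin{corollary}\label{cor: gr}
There is a constant $C_k'$ with the following property. Let $V$ be a real representation of $\widehat G$ with $V^G=0$ and
\[
\dim V\le kn-C_k'n^{1-\gamma}.
\]
Then every continuous $G$-map $V_k(\bR^n)\to V$ has a zero. In particular, if $V$ is a representation of $O(k)$, then every continuous section of the associated bundle over $\Gr_k(\bR^n)$ has a zero.
\end{corollary}

\begin{proof}
As a representation of $G$ we have $V=\bigoplus_{a\in A^\times}\bR_a^{n_a}$, and the multiplicities $n_a$ are invariant under permutations of the coordinates. A random permutation carries a given nonempty subset of $\bI_k$ into $J$ with probability at most $|J|/k$. Hence
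\[
n(J)\le\frac{|J|}{k}\dim V .
\]
Extend the given map to $(S^{n-1})^k$ by Tietze's theorem, and average over $G$ to make the extension equivariant. Adjoin the equations $\langle\xi_i,\xi_j\rangle=0$ for $i<j$, where $\xi_i\in S^{n-1}$ are the variables. They have the types $e_i+e_j$, and there are fewer than $k^2$ of them.

For $C_k'=k(kC_k+k^2+k)$, the enlarged system satisfies the hypothesis of Theorem \ref{th: main}(a) with $d_i=n-1$. Any of its zeros is an orthonormal frame at which the given map vanishes.
\end{proof}

If $\dim V>k(n-k)$, a generic section over $\Gr_k(\bR^n)$ has no zero. So the leading term $kn$ is optimal. Here are three instances.

\begin{corollary}\label{cor: forms}
Let $m$ be a positive integer.
\begin{enumerate}
\item[(a)] If $m\binom k2\le kn-C_k'n^{1-\gamma}$, then any $m$ skew forms on $\bR^n$ have a common isotropic $k$-plane.
\item[(b)] Under the same inequality, for any $m$ real symmetric $n\times n$ matrices there is an orthonormal $k$-frame in which the compressions of all of them are diagonal.
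\item[(c)] If $s$ is odd and $m\binom{k+s-1}{s}\le kn-C_k'n^{1-\gamma}$, then any $m$ real homogeneous polynomials of degree $s$ on $\bR^n$ vanish on a common $k$-plane.
\end{enumerate}
In each case the conclusion fails for generic data once the left-hand side is at least $kn$.
\end{corollary}

\begin{proof}
Apply Corollary \ref{cor: gr} to $m$ copies of the following representations: the skew forms on $\bR^k$, the symmetric $k\times k$ matrices with zero diagonal, and the forms of degree $s$ on $\bR^k$. None of them contains a nonzero $G$-fixed vector.

At each frame, evaluation maps the space of data onto the representation. By Sard's theorem, generic data give a map transverse to zero. Such a map has no zeros if $\dim V\ge kn>\dim V_k(\bR^n)$.
\end{proof}

We turn to hyperplanes. A \emph{mass} on $\bR^n$ is a Borel probability measure which vanishes on every affine hyperplane. We say that $k$ affine hyperplanes \emph{equipart} it if each of the $2^k$ orthants that they define has measure $2^{-k}$.

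\begin{corollary}\label{cor: ghr}
There is a constant $C_k''$ with the following property. If
\[
n\ge\frac{2^k-1}{k}\,j+C_k''j^{1-\gamma},
\]
then any $j$ masses on $\bR^n$ are simultaneously equiparted by $k$ mutually orthogonal hyperplanes. Together with Ramos's lower bound \cite{Ra}, this proves \eqref{tag: ddag}.
\end{corollary}

\begin{proof}
We use the standard test map. Write a point of $S^n$ as $(\xi,\zeta)\in\bR^n\times\bR$. For each of the $j$ masses $\mu$ and each $a\in A^\times$, define a function on $(S^n)^k$ by
\[
f_{\mu,a}\bigl((\xi_i,\zeta_i)_{i\in\bI_k}\bigr)=\int_{\bR^n}\prod_{i\in\supp a}\sign\bigl(\langle\xi_i,y\rangle+\zeta_i\bigr)\,d\mu(y).
\]
It is continuous by dominated convergence, and it is an equation of type $a$. Adjoin the equations $\langle\xi_i,\xi_{i'}\rangle=0$ for $i<i'$.

If $|J|=s$, the number of equations with types supported in $J$ is at most
\[
(2^s-1)j+k^2\le s\,\frac{2^k-1}{k}\,j+k^2,
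\]
because $(2^s-1)/s$ increases with $s$. On the other hand $d(J)=sn$ and $d=kn$. So \eqref{tag: dag} holds as soon as
\[
n-\frac{2^k-1}{k}\,j\ge k^2+C_k(kn)^{1-\gamma}.
\]
For a suitable $C_k''$ this follows from the hypothesis. Theorem \ref{th: main} then gives a common zero.

At this zero no $\xi_i$ vanishes, since otherwise $f_{\mu,e_i}=\pm1$. So we have $k$ genuine, mutually orthogonal hyperplanes. The numbers $f_{\mu,a}$ are the nontrivial Fourier coefficients of the function on $\{\pm1\}^k$ which records the measures of the orthants. They all vanish, so this function is constant.
\end{proof}

\begin{remark}
The mod $2$ Euler class of this test map, without the orthogonality conditions, is $\delta^j$. When $j$ is a power of $2$, each of its monomials contains a variable with exponent $2^{k-1}j$, which explains the size of the bound in \cite{MVZ}. In Drinfeld's ring $\prod_{a\ne0}x_a$ is a unit times $2$. The obstruction which replaces $\delta^j$ is thus the additive order of $1$ in the finite length ring $D/(u_1^\Lambda,\dotsc,u_k^\Lambda)$.
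\end{remark}

\appendix
\section{The de Rham--Witt complex}\label{s: a}

We collect here the facts used in Section \ref{s: 3}. The references are Illusie \cite[Chap.~I]{Il} and, for logarithmic poles, Hyodo and Kato \cite[\S4]{HK} and Mokrane \cite{Mo}.

Let $X$ be smooth of dimension $\nu$ over $\bF_2$. The de Rham--Witt complex $\WO_X^\bullet$ of level $c$ is a sheaf of differential graded $\bZ/2^c$-algebras. It is functorial in $X$ and vanishes in degrees greater than $\nu$. Its degree zero part is the sheaf $W_c\cO_X$ of Witt vectors of length $c$. We write $[s]$ for the Teichm\"uller representative of a function $s$, and $\dlog s=[s]^{-1}d[s]$ for a unit $s$.

The terms of the complex are quasi-coherent: on an affine scheme, passing to $\{s\ne0\}$ inverts $[s]$. Since $d([s]^{2^c})=0$, the differential is linear over $[s]^{2^c}$.

Let $E$ be a simple normal crossing divisor and let $j:U\to X$ be the inclusion of its complement. Then $\WO_X^\bullet(\log E)\subset j_*\WO_U^\bullet$ is the subalgebra generated by $\WO_X^\bullet$ and the forms $\dlog t$, where $t$ is a local equation of a component of $E$. If a divisor $\Gamma$ supported on $E$ has local equation $\phi$, we set locally
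\[
\WO_X^\bullet(\log E)(\Gamma)=[\phi]^{-1}\WO^\bullet_X(\log E).
\]
This is a subcomplex of $j_*\WO_U^\bullet$, because $d([\phi]^{-1}\omega)=[\phi]^{-1}(d\omega-\dlog\phi\wedge\omega)$.

\medskip\noindent{\bf (W1) The torus} \cite[I.2]{Il}. For $T=\operatorname{Spec}\bF_2[t_1^{\pm1},\dotsc,t_\nu^{\pm1}]$ there is a decomposition into subcomplexes, compatible with products,
\[
\WO^\bullet(T)=\bigoplus_{\alpha\in\bZ[1/2]^\nu}\Omega_\alpha^\bullet .
\]
The complex $\Omega_\alpha^\bullet$ consists of the forms $t^\alpha\omega$, where $\omega$ is a $\bZ_2$-combination of products of the $\dlog t_i$, such that
\[
d(t^\alpha\omega)=t^\alpha\Bigl(\sum_i\alpha_i\dlog t_i\Bigr)\wedge\omega
\]
also has coefficients in $\bZ_2$. These forms are taken modulo the images of $V^c$ and $dV^c$, where $V(t^\alpha\omega)=2t^{\alpha/2}\omega$. If $\alpha$ is integral, $\Omega^\bullet_\alpha$ is the Koszul complex of $\alpha$ over $\bZ/2^c$. Otherwise it is acyclic.

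In degree zero this identifies $W_c(\bF_2[t^{\pm1}])$ with a subring of $(\bZ/2^c)[t^{\pm1/2^\infty}]$, the ring of Witt vectors of the perfection. For $g\in\bZ[t^{\pm1}]$ and $r\ge c$, the Teichm\"uller representative of the reduction of $g$ is
\[
g\bigl(t_1^{1/2^r},\dotsc,t_\nu^{1/2^r}\bigr)^{2^r}\bmod2^c .
\]

\medskip\noindent{\bf (W2) Affine space.} If $Z\subset X$ is a smooth divisor with ideal $I_Z$, then the kernel of $\WO_X^\bullet\to\WO_Z^\bullet$ is the differential ideal generated by $W_c(I_Z)$.

For $X=\bA^\nu$ and $E=\{t_1\cdots t_\nu=0\}$, the global sections of $\WO_X^\bullet(\log E)$ are $\bigoplus_{\alpha\ge0}\Omega^\bullet_\alpha$. Twisting shifts the bounds on $\alpha$. The differential ideal generated by $W_c(t_i\cO)$ is the sum of the components with $\alpha\ge0$ and $\alpha_i>0$. Indeed, if $2^s$ is the least common denominator of $\alpha$, then $\Omega_\alpha^\bullet$ is spanned by the products of $V^s[t^{2^s\alpha}]$ and $dV^s[t^{2^s\alpha}]$ with the forms $\dlog t_l$.

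The quotient by this ideal is the sum of two copies of the logarithmic complex of the hyperplane $t_i=0$, one of them multiplied by $\dlog t_i$. In particular, it has no nonzero sections supported on a proper closed subset of that hyperplane.

\medskip\noindent{\bf (W3) The standard filtration} \cite[I.3.9]{Il}, \cite[Thm.~4.4]{HK}. Let $\Phi$ be the Frobenius map of $X$, and write $\Omega^l=\Omega^l_X(\log E)$. Let $B_s^l\subset Z_s^l\subset\Phi^s_*\Omega^l$ be the higher boundaries and cycles defined by the Cartier operator. The kernel of the surjection $W_{s+1}\Omega^l_X(\log E)\to W_s\Omega_X^l(\log E)$ is an extension of $\Phi_*^s\Omega^{l-1}/Z_s^{l-1}$ by $\Phi^s_*\Omega^l/B_s^l$. The Cartier isomorphism filters these two sheaves by Frobenius direct images of the vector bundles $\Omega^{l'}$ and $B_1^{l'}$.

Consequently $\WO^l_X(\log E)(\Gamma)$ has a finite filtration with quotients of the form
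\[
\Phi_*^s\bigl(\mathcal G\otimes\cO(2^s\Gamma)\bigr),\qquad s\ge0,
\]
where $\mathcal G$ runs through a finite list of vector bundles that does not depend on $c$. We use two consequences of this.
\begin{itemize}
\item Sections of $\WO^l_X(\log E)(\Gamma)$ extend uniquely across closed subsets of codimension at least $2$.
\item Suppose that $X$ is projective and $\Gamma$ is a sufficiently large multiple of an ample divisor supported on $E$. Then, by Serre's theorem, $H^i\bigl(X,\WO_X^l(\log E)(\Gamma)\bigr)=0$ for all $i>0$, all $l$ and all $c$.
\end{itemize}

\end{document}
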